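# Open Addressing at All Load Factors at Once: Terraced Cuckoo Hashing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present terraced cuckoo hashing, an open-addressed hash table with no load-factor parameter. Whenever the table is $1-\epsilon$ full, queries take *worst-case* time $O(\log\epsilon^{-1})$ and expected time $O(1)$, while insertions and deletions take expected time $O(\log\epsilon^{-1})$. The bounds hold all the way to a completely full array, and the array can gain or lose a slot for the cost of one insertion. This answers four questions of Krapivin and Kuszmaul, on resizing, constant expected query time, load factor $1$, and adapting to the current load. A simpler variant supports every operation in worst-case logarithmic time at load factor $1$, with high probability.

## 1 Introduction

An open-addressed hash table keeps its keys in an array and looks for a key by reading slots in a predetermined order. Cuckoo hashing [PR01] and its generalizations [FPSS05, DW07] limit how many slots a query can read. At load factor $1-\epsilon$, the best possible limit is $\Theta(\log\epsilon^{-1})$. Until recently, the best update time known to be compatible with it was $O(\epsilon^{-1})$ [KM25]. Krapivin and Kuszmaul [KK26] reduced this to $O(\log\epsilon^{-1})$ with *braided cuckoo hashing*.

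Their table for $n$ keys must be given a value $\epsilon\ge n^{-1/4}$ in advance. It cannot be filled beyond that point, and its time bounds do not improve when it is emptier. They ask whether one can also have

1. dynamic resizing,
2. expected query time $O(1)$,
3. load factor exactly $1$, and
4. running times that follow the current value of $\epsilon$.

They suggest approaches to the first two, and expect the last two to need new techniques.

The fourth question has a basic obstacle. A half-full table must keep each key among its first $O(1)$ probes, and a full table cannot do so. Yet the load can pass from $1-\epsilon$ to $1$, or back, in about $\epsilon n$ operations. For small $\epsilon$, this leaves no time even to read the array.

**This paper: One table for every load factor.** We give a single table with all four properties. Suppose it currently has $n$ keys in $m$ slots, and put $\epsilon=\max\{m-n,1\}/m$. An *update* inserts a key, deletes a key, appends a slot to the array, or removes the last slot.

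**Theorem 1.1 (Main Theorem).** *There is an open-addressed hash table with $O(1)$ words of metadata that supports every oblivious update sequence maintaining $n\le m$. For each operation, with $\epsilon$ measured at the time of that operation:*

- *a query takes worst-case time $O(\log\epsilon^{-1})$;*
- *a query, positive or negative, takes time more than $s$ with probability $O(2^{-\gamma s})$ for a constant $\gamma>0$, and so takes expected time $O(1)$;*
- *an update takes expected time $O(\log\epsilon^{-1})$.*

*An update may use scratch memory, at most proportional to its running time, which it releases when it finishes.*

For example, a changing set of $n$ keys can be kept in exactly $n$ slots, with queries taking $O(\log n)$ time in the worst case and $O(1)$ in expectation. Also, filling a fixed array from empty to full takes expected total time $O(m)$.

Both query bounds are optimal for probe sequences fixed in advance. Draw the keys at random, and let $p_z$ be the probability that slot $z$ is among a key's first $s\le m/2$ probes. Since $\sum_z p_z\le s$, convexity shows that the expected number of slots reached by no key in $s$ probes is at least $m(1-s/m)^n\ge me^{-O(s)}$. Each such slot is empty or holds a key needing more than $s$ probes. The update bound is within a factor $O(\log\log\epsilon^{-1})$ of the lower bound in [KK26].

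Unlike the main theorem of [KK26], Theorem 1.1 bounds update times only in expectation and uses scratch memory. Neither concession is needed for load factor $1$ alone.

**Theorem 1.2.** *For every $m$, there is an open-addressed hash table with $m$ slots and $O(1)$ further words of memory that can hold up to $m$ keys. On any oblivious sequence of polynomially many insertions, deletions and queries, with high probability in $m$, every operation succeeds in time $O(\log m)$.*

This extends the guarantee of [KK26] to the missing range $0\le\epsilon<n^{-1/4}$.

We inherit two ideas from braided cuckoo hashing. Bins form a layered graph of constant degree in which each key chooses an edge, and a deletion refills its hole by pulling keys back through the layers. We add three more.

First, the number of keys sent along each edge is prescribed by a formula that is linear in the key counts, up to rounding. The formula stays meaningful when it asks for something impossible, such as sending $-3$ keys. A local failure therefore has no effect on the analysis elsewhere. On a suitable graph, we can control these numbers all the way to a layer with one bin, which allows load factor $1$.

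Second, bins in layer $i$ have size $\Theta(i)$, whatever the load. Impossible requests do occur with bins this small. We handle one by rearranging a subgraph around it as a $d$-ary cuckoo table, while keeping the prescribed numbers on that subgraph's boundary. A subgraph spanning $t$ layers needs $d=O(t)$, and needs rearranging with probability exponentially small in $t$.

Third, the load determines only *how many* layers are kept full. Changing this number affects an $O(\epsilon)$ fraction of the array, which we can afford to rebuild.

**Related work.** Rainbow hashing [BKZ24] has $O(1)$ expected-time queries and $O(\log\log\epsilon^{-1})$ expected-time updates, with resizing and load factor $1$, but no logarithmic worst-case query bound. Our nested subproblems with local failure modes, and our randomly timed rebuilds, are modeled on that work. Bubble-up cuckoo hashing [KM25] has $O(1)$ expected-time positive queries. Its insertion time adapts to the current load, but its worst-case query time is set by the maximum load. Constant expected query time in a full table is also known for two-choice linear probing [ABKS26]. Without deletions, insertions and positive queries can both take $O(1)$ expected time at every load [FKK26]. If queries may choose their probes adaptively, all operations can take constant time [BKZ25].

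Several of our tools are borrowed. Storing bits in the order of pairs of keys goes back to Munro [Mun86], and backyards to [ANS10]. Comparing a rounded process with a linear one is standard in load balancing [RSW98], and randomly initialized round-robin splitters appear in [HT06]. Our graph is a de Bruijn-type shift graph, and our slot order is the van der Corput order.

## 2 Preliminaries

The array has slots $0,\ldots,m-1$. A slot is empty or holds one key, each key is stored once, and keys can be compared. We write $f=m-n$ and read $\log\epsilon^{-1}$ as at least $1$. The table starts empty.

A key's probe sequence is determined by the key, the array size and the current hash functions. A query reads a prefix of it. As usual in cuckoo hashing, hash functions are fully random and a rebuild may draw new ones. Evaluating a hash function, or reversing the bits of an index, takes one step.

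We use one large constant $C$. Running times may hide factors depending on $C$, but constants hidden in exponents are absolute. For instance, $C\cdot 2^{O(t)}\cdot2^{-\Omega(Ct)}=2^{-\Omega(Ct)}$ for $t\ge1$. We assume that $m$ is large in terms of $C$, since smaller arrays can simply be scanned.

We use the Chernoff, Bernstein, Azuma and McDiarmid inequalities, along with the standard analysis of cuckoo hashing.

**Lemma 2.1** ([PR01]; see also [DM03]). *Consider a two-choice cuckoo table with $S$ slots and a fixed set of at most $0.45S$ keys. In the cuckoo graph of this set, the component of a given key has expected size $O(1)$, and has more than one cycle with probability $O(S^{-2})$. If it has at most one cycle, the key can be inserted into any legal placement of any subset of the other keys, in time linear in the size of the component.*

## 3 Paper Outline

Section 4 gives the layout. Section 5 says where keys belong and how queries find them. It relies on a concentration bound, the Flow Theorem, whose proof is deferred to Section 9. Section 6 implements updates while the load stays in one range. Section 7 lets the load and the array size vary freely, and proves Theorem 1.1. Section 8 proves Theorem 1.2.

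## 4 The Basic Hash-Table Layout

The layout depends on an integer $K=\Theta(\log m)$ and uses the following notation.

| Symbol | Meaning | Value |
|---|---|---|
| $M$ | number of cells | $32\cdot4^K$ |
| $\beta$ | average slots per cell | $m/M$ |
| $b_i$ | bins in layer $i$ | $4^{K-i}$ |
| $N_i$ | cells above layer $i$ | $(i+32)b_i$ |
| $c_i$ | cells per bin in layer $i$ | $3i+92$ |
| $B_i$ | nominal slots per bin in layer $i$ | $\beta c_i$ |
| $F_i$ | keys leaving layer $i$ at full load, divided by $\beta$ | $c_{i+1}b_i/5$, with $F_0=0$ |

Until Section 8, we assume $C\le\beta\le5C$. For $i\ge 1$, we have $1\le c_{i+1}/c_i\le1.04$ and $3.8\le F_i/F_{i+1}\le4$.

**Cells.** Slot $z$ belongs to the *cell* whose number is the reversal of the $(\log_2M)$-bit string $z\bmod M$. A dyadic interval of cells then corresponds to a residue class of slots. So, for every $m$,
$$\text{a dyadic interval of $g$ cells has between $\beta g-1$ and $\beta g+1$ slots.}\tag{1}$$

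**Layers and bins.** For $1\le i\le K$, *layer* $i$ consists of the $c_ib_i$ cells numbered in $[N_i,N_{i-1})$. Its cells that are congruent to $q$ modulo $b_i$ form *bin* $q$. We view $q$ as a string of $2(K-i)$ bits, most significant first. The number of slots in the bin, $\operatorname{cap}(q)$, is within $c_i$ of $B_i$.

The remaining cells $[0,N_K)$ form a single bin, called layer $K+1$. Set $L=K-4$. The layers above $L$ make up the *attic*, which has $O(K)$ slots.

**Edges.** A bin $q$ in layer $i<K$ has eight outgoing edges, labeled by the strings $a\in\{0,1\}^3$. To find the head of edge $(q,a)$, prepend $a$ to $q$ and delete the last five bits. The result is a bin of layer $i+1$. Each bin in layers $2,\ldots,K$ has $32$ incoming edges, some possibly parallel.

**Homes and types.** Each key hashes to a *home* bin. The home lies in one of the first $i$ layers with probability
$$P_i=(M-N_i+F_i)/M\qquad(0\le i\le K),$$
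and is uniform within its layer. Thus a given bin of layer $i\le K$ is chosen with probability $\mu_i/M$, where
$$\mu_1=c_1+c_2/5,\qquad \mu_i=(c_i+c_{i+1})/5\le0.41c_i\quad(i\ge2).$$
A key homed below layer $K$ also hashes to a uniformly random edge leaving its home, called its *type*. Ordinarily the key is stored at one end of that edge. If it is at the head, we say it is *forwarded*.

**Blocks.** Let $T$ be the largest power of two that is at most $K/100$, and let $1\le t\le T+4$. For a bin in layer $i\le t$, consider the $2(K-1)-5(t-1)$ bits that follow its first $3(i-1)$ bits. Every edge within layers $1,\ldots,t$ preserves this substring. The bins of these layers that share a given substring form a *$t$-block*.

All $t$-blocks have the same shape. There are $M/(4\cdot32^t)$ of them, so each has at most $4\cdot32^t$ cells. Blocks are nested as $t$ increases, and no edge enters a block from outside.

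For each power of two $t\le T$, a key homed in a $t$-block also hashes to $Ct$ independent uniform cells of that block. These are its *spare cells* of height $t$.

## 5 Static Placement

### 5.1 Flows

Let $A(q)$ count the keys with home $q$, and let $A(e)$ count the keys of type $e$. Each bin hashes to a uniform offset $\omega(q)\in\{0,\ldots,7\}$. Working upward from layer $1$, define the *surplus* of each bin and the *flow* on each edge by
$$\sigma(q)=A(q)+\operatorname{in}(q)-\operatorname{cap}(q),\qquad
\phi(q,a)=\left\lfloor\frac{\sigma(q)+((a+\omega(q))\bmod 8)}{8}\right\rfloor,\tag{2}$$
where $\operatorname{in}(q)$ is the total flow entering $q$. These integers may be negative.

The eight flows leaving $q$ sum to $\sigma(q)$. Each is within $1$ of $\sigma(q)/8$, and has mean $\sigma(q)/8$ over the choice of $\omega(q)$. Changing $\sigma(q)$ by $\pm1$ changes exactly one of them, which can be identified from $\sigma(q)\bmod8$.

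We would like to forward exactly $\phi(e)$ keys of type $e$. Call $e$ *feasible* if $0\le\phi(e)\le A(e)$.

The nominal values of $A(q)$ and $\sigma(q)$ in layer $i$ are
$$\alpha_i=\frac{n\mu_i}{M},\qquad
\bar\sigma_i=\frac{nP_i-\beta(M-N_i)}{b_i}=\frac{\beta F_i-fP_i}{b_i}.$$
They satisfy
$$\bar\sigma_0=0,\qquad \bar\sigma_i=\alpha_i+4\bar\sigma_{i-1}-B_i,\qquad \bar\sigma_{i-1}\le B_i/5.\tag{3}$$

Let $\delta=10^{-5}$. A bin $q$ in layer $i\le K$ is *typical* if $\sigma(q)$ is within $\delta B_i$ of $\bar\sigma_i$, $A(q)$ is within $\delta B_i$ of $\alpha_i$, and $A(e)$ is within $\delta B_i$ of $\alpha_i/8$ for each outgoing edge $e$. The bin of layer $K+1$ is typical if $A(q)\le\operatorname{cap}(q)$.

**Theorem 5.1 (Flow Theorem).** *Fix any $n\le m$ keys. A given bin of layer $i$ is atypical with probability $e^{-\Omega(B_i)}$. This remains true after conditioning on the homes and types of any two keys.*

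Since $B_i\ge3Ci$, this probability is $2^{-\Omega(Ci)}$.

### 5.2 Regimes

At any time, the table is in a *regime* $\ell\in\{0,\ldots,L\}$. Layers $1,\ldots,\ell$ are *rigid*, and will be kept exactly full. Higher layers are *soft*. In a soft layer, we replace the surplus in (2) by
$$\sigma^+(q)=\max\{0,\ A(q)+\operatorname{in}(q)-\operatorname{cap}(q)\}$$
and compute outgoing flows from $\sigma^+$. Typicality always refers to the original quantities in (2).

Regime $L$ is special. There we treat the attic as one bin that holds every key not stored in a rigid layer.

Regime $\ell$ is *admissible* if
$$f\le\beta F_\ell/3\quad\text{(when $\ell\ge1$)}\qquad\text{and}\qquad f\ge\beta F_{\ell+1}/10\quad\text{(when $\ell<L$)}.$$

**Lemma 5.2.** *Let $\ell$ be admissible, and let $q$ be a bin of layer $i$.*

*(a) If $i\le\ell$ and $q$ is typical, then each edge $e$ leaving $q$ has $\phi(e)\ge B_i/100$ and $A(e)-\phi(e)\ge B_i/100$.*

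*(b) Suppose $i>\ell$ and $\ell<L$, and that $q$ and all bins in layers $\ge\ell$ with a path to $q$ are typical. Then either $\sigma^+(q)=0$, or else $i\le\ell+3$ and each edge $e$ leaving $q$ has $A(e)-\phi(e)\ge B_i/100$.*

*Proof.* (a) Admissibility gives $fP_i\le\beta F_i/3$, so $\bar\sigma_i\ge2B_i/15$. By (3), $\alpha_i-\bar\sigma_i\ge B_i/5$. Divide both bounds by $8$. Typicality and rounding lose at most $2\delta B_i+1$.

(b) Put $g_i=\max\{0,\bar\sigma_i\}$, $\eta_\ell=\delta$ and $\eta_i=4\eta_{i-1}+3\delta$. Then $\eta_i<0.01$ for $i\le\ell+4$. We show by induction that, for $\ell\le i\le\ell+4$, each bin under consideration sends out total flow at most $g_i+\eta_iB_i$. For layer $\ell$, if it exists, this follows from typicality.

The bound for layer $i-1$ gives
$$\operatorname{in}(q)\le4g_{i-1}+(4\eta_{i-1}+\delta)B_i,\tag{4}$$
where $\delta B_i$ covers the rounding on $32$ edges. Since $\operatorname{cap}(q)\ge(1-\delta)B_i$,
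$$A(q)+\operatorname{in}(q)-\operatorname{cap}(q)\le(\alpha_i+4g_{i-1}-B_i)+\eta_iB_i.\tag{5}$$
If $\bar\sigma_{i-1}\ge0$, the term in parentheses equals $\bar\sigma_i$. Otherwise $i\ge2$ and the term is at most $-B_i/2$. Either case completes the induction.

Next, $P_{\ell+3}\ge P_1\ge0.74$ and $F_{\ell+1}\ge14.4F_{\ell+3}$. Admissibility therefore gives $fP_{\ell+3}\ge\beta F_{\ell+3}$, that is, $g_{\ell+3}=0$. So (5) is negative in layer $\ell+4$. Higher bins receive no flow, and have $\sigma^+=0$ by typicality.

Finally, suppose $\sigma^+(q)>0$. By (3) and (4),
$$A(q)-\sigma^+(q)=\operatorname{cap}(q)-\operatorname{in}(q)\ge0.19B_i.$$
Dividing by $8$ as in (a) finishes the proof. ∎

### 5.3 Working Around Infeasible Edges

Regime $\ell$ is *low* if $\ell<T$, and *high* otherwise. Let $t^*$ be the largest power of two that is at most $\min\{\ell,T\}$, with $t^*=0$ when $\ell=0$.

**Nodes.** A *node* of height $t$ is a $t$-block, where $t\le t^*$ is a power of two. Its *children* are the nodes of height $t/2$ inside it. Its *exit edges* are the edges leaving its layer $t$.

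Suppose that a node's exit edges are feasible, and set aside the $\phi(e)$ smallest keys of type $e$ for each exit edge $e$. Summing (2) over the node shows that the remaining keys homed in it are exactly as numerous as its slots. A *scrambling* assigns these keys to distinct slots, each key within one of its spare cells of height $t$.

We make two definitions by induction on the height.

- A node is *regular* if its children are storable and all edges leaving its layers $i\in(t/2,t]$ are feasible.
- A node is *storable* if it is regular, or if its exit edges are feasible and it has a scrambling.

**Units.** In a low regime, the *units* are the $(\ell+4)$-blocks. In a high regime, the whole table is one unit. A unit is *sound* if its nodes of height $t^*$ are storable, all edges leaving its layers above $t^*$ are feasible, and $\sigma^+=0$ in its layers $\ge\ell+4$. In regime $L$, we impose no conditions on the attic.

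A sound unit is stored as follows. Each maximal irregular node is storable. We store it by a scrambling and forward the keys that were set aside. Every other bin is *plain*: it holds $\phi(e)$ keys of each incoming type $e$, together with its own keys that are not forwarded. By (2), rigid bins are then exactly full and soft bins do not overflow. In regime $L$, the attic has room because $n\le m$.

Call a node of height $t$ *troubled* if it has an atypical bin in a layer $\ge t/2$, or a child with feasible exit edges but no scrambling. Call a unit troubled if it has a troubled node of height $t^*$ or an atypical bin in a layer $\ge t^*$. By Lemma 5.2, when $\ell$ is admissible, untroubled nodes are regular and untroubled units are sound.

**Lemma 5.3.** *A given node of height $t$ is troubled with probability $2^{-\Omega(Ct)}$. A given unit is troubled with probability $2^{-\Omega(C(\ell+1))}$ in a low regime, and at most $m^{-10}$ in a high regime. These bounds hold after conditioning on the homes and types of any two keys.*

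*Proof.* Fix all homes, types and offsets. Consider a node of height $t$ with $N=O(C32^t)$ slots and feasible exit edges. The $N$ keys to be scrambled are now determined, and their spare cells are still random.

Suppose there is no scrambling. By Hall's theorem, for some $x\in[1,N]$ there are $x$ keys whose spare cells all lie in a set of cells with $x-1$ slots. Put $z=N-x+1$ and $k=\min\{x,z\}$. There are at most $\binom Nx\binom N{x-1}\le N^{2k}$ choices of these keys and cells. Cell sizes differ by less than a factor of two, so the avoided cells form at least a $z/(2N)$ fraction of the node's cells. Each choice therefore has probability at most
$$e^{-Ctxz/(2N)}\le e^{-Ctk/4}.$$
The total is at most $2\sum_{k\ge1}(N^2e^{-Ct/4})^k=2^{-\Omega(Ct)}$.

The bound for nodes now follows from Theorem 5.1 and a union bound over $2^{O(t)}$ bins and children. A low unit has $2^{O(\ell+1)}$ bins and $t^*\ge\ell/2$. A high unit has at most $m$ bins and $t^*=T=\Omega(\log m)$. One more union bound handles each case. ∎

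**The backyard.** In a low regime, a unit may be *dead*, meaning that its slots are all empty. The keys homed in dead units, and the keys homed above layer $\ell+4$, are kept in an ordinary cuckoo table called the *backyard*. It occupies those slots above layer $\ell+4$ whose indices are less than $m_0$, where $m_0\le m$ is a parameter set in Section 7. Each low regime has its own backyard hash functions.

The table is *valid* if every unit is either dead or is sound and stored as described. High regimes have no backyard and no dead unit.

**Building from scratch.** Given its keys, a $t$-block can be tested and built in time $2^{O(t)}$ plus time linear in the number of keys, using bipartite matching to find scramblings. A matching is needed only at irregular nodes, and each key has an exit type for at most one node. By Lemma 5.3, the whole table can therefore be built in expected time $O(m)$, apart from backyard insertions. In a low regime, the unsound units start out dead.

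### 5.4 Queries

Two occupied slots in one cell store a bit in the relative order of their keys. Swapping them leaves both keys in legal positions. We use four such pairs in the first cell of a bin, as follows.

- Every plain rigid bin stores its *counter*, $\sigma(q)\bmod8$.
- The first bin in the top layer of a node stores the node's *flag*. The flag is $1$ exactly when the node is scrambled or lies inside a scrambled node.

The probe sequence of a key $x$ homed in layer $i$ has $K$ stages. Stage $s$ contains:

1. if $s\le T$, the two backyard slots of $x$ for regime $s-1$;
2. if $s=i<K$, the bins at both ends of the type of $x$;
3. if $s$ is a power of two and $i\le s\le T$, the spare cells of $x$ of height $s$, and the flag slots of the $s$-block containing its home;
4. if $s=K$, the attic.

The first $s$ stages contain $O(s)$ slots, and the sequence does not depend on the regime.

A query stops when it finds $x$. In a low regime it also stops after stage $\ell+4$, by which point it has read every possible position of $x$. Finally, it stops after a stage $t\le t^*$ in which the flag slots are occupied and read $0$. In that case the unit is alive and any scrambled node containing the home has height below $t$, so again every possible position has been read.

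Since $K=O(T)$, a query in a valid table always takes time $O(\ell+1)$.

## 6 Dynamic Placement

In this section, $\ell$ is fixed and is admissible both before and after the update. The *base* of an update is the home of its key, or the bin that gains or loses a slot.

In a low regime, the base may be above layer $\ell+4$ or in a dead unit. A key update then goes to the backyard. A slot update needs no work, because the array size never falls below $m_0$. For $\ell\ge1$, we recognize a dead unit by reading one of its layer-1 slots.

For $\ell=0$ there is no such test, so a dead unit simply starts afresh. It is maintained for those of its keys that are not in the backyard, and a deleted key is removed from wherever it is found. Units have constant size in this regime, so each update costs $O(1)$ time and $O(1)$ backyard insertions. It remains true that a unit's keys enter the backyard only after the unit has been unsound.

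**Chains.** Suppose the base is in a live unit. We first read the flags of the nodes containing it. If they are all $0$, we start a chain.

An insertion, or the removal of an occupied slot, leaves a key *in hand* at the base. A deletion, or a new slot, leaves a *hole* there. Removing an empty slot needs no work. To delete a forwarded key, we first search its home for a key of the same type and swap the two. The chain then repeats one of the following steps.

- **Key in hand at bin $p$.** If $p$ is soft and has a free slot, store the key and stop. Otherwise, let $e$ be the outgoing edge whose flow increases. Search $p$ for a key of type $e$, exchange it with the key in hand, and continue at the head of $e$.
- **Hole at bin $p$.** If $p$ is soft and forwards nothing, stop. Otherwise, let $e$ be the outgoing edge whose flow decreases. Search the head of $e$ for a key of type $e$, move it into the hole, and continue at the head.

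In regime $L$, a chain ends when it reaches the attic.

At a rigid bin, the counter identifies $e$. At a soft bin, we find $\sigma^+(p)$ by scanning the eight heads. A search from layer $i$ reads up to $c_i$ random cells of the bin being searched, and then scans that bin. The attic is always scanned. We read a bin's stored bits before changing it and rewrite them afterward.

The chain gets *stuck* if a search finds nothing, or if a key in hand meets a full bin in a layer $\ge\ell+4$.

**Repairs.** If some flag was $1$, we *repair* the highest flagged node containing the base. If a chain gets stuck on an edge leaving layer $i\le t^*$, we repair the lowest node that contains the base and has height at least $i$. If it gets stuck any higher, we repair the unit.

To repair a node, collect the keys homed in it. They are in its slots, in the heads of its exit edges, or in hand. Apply the update to this collection and recompute the node.

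If the node is storable, rewrite it along with its forwarded keys. Exactly one exit flow has changed, by $\pm1$, so we resume the chain at the head of that edge. If the node is not storable, repair its parent, or the unit if it has no parent.

To repair a low unit, recompute it in the same way. If it is sound, rewrite it. Otherwise, kill it by moving its keys to the backyard. If a high unit needs repair, we *abort*, an event handled in Section 7.

**Lemma 6.1.** *An update that does not abort leaves the table valid, and it kills a unit only if that unit is unsound. It takes expected time $O(\ell+1)$, apart from backyard insertions, of which it makes $O(1)$ in expectation. In a high regime, it aborts with probability $O(m^{-10})$.*

*Proof.* After a successful chain step, the number of keys forwarded on its edge equals the new flow, so the edge is still feasible. Hence the nodes through which the chain passes stay regular, and a unit in which it finishes stays sound. Repairs restore validity by construction.

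For the running time, condition on the base. Consider a step at a rigid bin $p$ of layer $i$. If $p$ was typical before the update, Lemma 5.2(a) shows that each random cell has constant probability of holding a key of the required type. The step then takes expected time $O(1)$. Otherwise it takes time $O(B_i)$.

At most $8^i$ bins of layer $i$ are reachable from the base. The expected cost in layer $i$ is therefore
$$O(1)+O(B_i)\cdot8^i\cdot2^{-\Omega(Ci)}=O(1).$$
The initial query, the flags and the $O(1)$ steps involving soft bins or the attic cost $O(\ell+1)$ in total.

A node is repaired only if it was scrambled, one of its searches failed, or one of its children ceased to be storable. In each case, the node is troubled before or after the update. The same holds for a unit, using both parts of Lemma 5.2.

A stored node of height $t$ has at most as many keys as fit in its slots and the heads of its exit edges, so its repair takes time $2^{O(t)}$. By Lemma 5.3, node repairs cost $\sum_t2^{O(t)}2^{-\Omega(Ct)}=O(1)$ in expectation. The same calculation bounds the cost of repairing a low unit and the number of keys it sends to the backyard. Lemma 5.3 also gives the abort probability. ∎

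## 7 Changing the Load Factor and the Array Size

### 7.1 Phases and Epochs

Time is divided into *phases*. A phase beginning at array size $m$ sets $m_0=\lceil0.97m\rceil$ and chooses $K$ so that $\beta_0=m_0/M$ lies in $[C,4C)$. It draws new hash functions and builds the table from scratch. It is scheduled to last for a uniformly random number of updates between $m/100$ and $m/50$. Throughout the phase, the array size stays in $[m_0,1.06m_0]$.

A phase aborts if a high unit is unsound when built or needs repair, if the backyard's load would exceed $0.45$, or if a backyard insertion fails. A new phase then begins immediately, with the current update applied.

A phase is divided into *epochs*. Put $\Phi_i=\beta_0F_i$. An epoch takes as its regime the largest $\ell\in[1,L]$ for which $f\le\Phi_\ell/4$ at its start, or $\ell=0$ if there is none. It lasts for a uniformly random number of updates between $\Phi_{\ell+1}/16$ and $\Phi_{\ell+1}/8$. This schedule is independent of the phase's hash functions. The metadata consists of $n,m,m_0,K,\ell$, two countdowns and the number of backyard keys.

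Each update changes $f$ by one. For the longest time that an epoch can last, we therefore have
$$f\le0.29\,\Phi_\ell\quad(\text{if }\ell\ge1),\qquad f\ge\Phi_{\ell+1}/8\quad(\text{if }\ell<L).$$
These bounds have four consequences.

- The regime stays admissible, even if $f$ is perturbed by one.
- The regimes of consecutive epochs differ by at most one.
- We have $f+K=\Theta(\Phi_{\ell+1})$.
- We have $\ell\le\log_2\epsilon^{-1}$, because $\max\{f,1\}\le\beta N_\ell/3\le m2^{-\ell}$ when $\ell\ge1$.

In the next two subsections, we analyze one phase and condition on its schedule.

### 7.2 Changing the Regime

Suppose an epoch in regime $\ell$ is followed by one in regime $\ell'$, and let $h=\min\{\ell,\ell'\}$. If $h=0$, we build the table from scratch. Otherwise, we take out all keys stored above layer $h$, including the backyard, and group them by home and type.

Flows leaving layers $1,\ldots,h$ are the same in both regimes. We can usually read off those leaving layer $h$ by counting the removed keys of each type.

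If $h\ge T$, this is always possible. We compute the higher flows and put the keys back, aborting if the table is unsound.

If $h<T$, we treat each $(h+5)$-block separately. Call it *damaged* if it contained a dead unit or a scrambled node of height $h+1$. We test this with $O(1)$ probes before removing any keys.

In an undamaged block, we leave layers $1,\ldots,h$ alone and compute the higher flows. If they are feasible and $\sigma^+$ vanishes where required, we put the keys back. In every other case, we rebuild the block from scratch, killing its unsound units or aborting if $\ell'$ is high. Keys homed above layer $\ell'+4$ go to the new backyard if $\ell'$ is low, and to their homes otherwise.

**Lemma 7.1.** *Unless it aborts, this procedure produces a valid table in which only unsound units are dead. It takes expected time $O(\Phi_{\ell+1})$, apart from $O(\Phi_{\ell+1})$ backyard insertions.*

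*Proof.* If $h=0$, then $\Phi_{\ell+1}=\Theta(m)$ and the claim follows from Section 5.3. Suppose $h\ge1$.

Wherever layers $1,\ldots,h$ are left alone, the nodes of height at most $h$ keep their status. A node of height $h+1$ there, in either regime, is regular. So these layers are already stored correctly for the new regime.

There are $O(\beta N_h)=O(\Phi_{\ell+1})$ slots above layer $h$. This bounds the number of backyard insertions and all work other than block rebuilds.

A block is rebuilt only if it is damaged or has an atypical bin in layers $h,\ldots,h+5$. The old epoch had at most $m$ units and $m$ updates. Each unit started dead, and each update killed a unit, with probability $2^{-\Omega(Ch)}$. Together with Theorem 5.1 and Lemma 5.3, this shows that $m2^{-\Omega(Ch)}$ blocks are rebuilt in expectation. Each costs $2^{O(h)}$, plus time linear in its number of removed keys. Since $\Phi_{\ell+1}=\Omega(m4^{-h})$, the total is $O(\Phi_{\ell+1})$. ∎

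### 7.3 Bounding the Number of Backyard Keys

**Lemma 7.2.** *Fix a key $x$, present or absent, and an epoch in a low regime $\ell$. The probability that $x$ is homed in a unit that is ever unsound during the epoch is $2^{-\Omega(C(\ell+1))}$.*

*Proof.* Let $u$ be the number of units, so that $m/u=O(C32^\ell)$. Call an update *relevant* if it is not an update to $x$ and its base lies in the same unit as the home of $x$. All units are equally likely to contain that home, so each update is relevant with probability at most $1/u$.

Soundness depends only on a unit's own keys, offsets and slots. Between relevant updates, the unit of $x$ can change only by gaining or losing $x$. It therefore suffices to test this unit with and without $x$, at the start of the epoch and after each relevant update.

The regime is admissible in each such test. Apply Lemma 5.3, conditioning on the hashes of $x$ and of the updated key, if there is one. The total probability is at most
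$$2(1+m/u)\,2^{-\Omega(C(\ell+1))}=2^{-\Omega(C(\ell+1))}.\qquad∎$$

**Lemma 7.3.** *At a given time in a low regime, the backyard's load exceeds $0.45$ with probability at most $m^{-10}$.*

*Proof.* By (1), the backyard has $S=\beta_0N_{\ell+4}\pm O(K)$ slots. Thus $S=\Omega(m4^{-\ell})=\Omega(m^{0.99})$.

We have $N_i-F_i\le0.41N_i$ for $i\ge1$. The number of keys homed above layer $\ell+4$ therefore has mean at most $0.41\cdot1.06\,\beta_0N_{\ell+4}$. By a Chernoff bound, it is at most $0.44S$ except with probability $m^{-\omega(1)}$.

For each unit that has been unsound so far in the epoch, count the present keys homed in it, truncating the count at $m^{0.1}$. Let $Z$ be the sum of these counts. A unit's expected count is $O(C32^T)=O(m^{0.03})$, so truncation has an effect only with probability $m^{-\omega(1)}$. By Lemma 7.2, $\mathbb E Z\le S/200$.

The variable $Z$ depends on the offsets and on the hash values of the keys appearing in the epoch. These are $O(m)$ independent inputs. Changing one affects at most two units, and so changes $Z$ by at most $2m^{0.1}$. McDiarmid's inequality gives $Z\le S/200+m^{0.7}\le S/100$, except with probability $e^{-\Omega(m^{0.2})}$. ∎

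### 7.4 Proof of Theorem 1.1

The table is valid after each update, and $\ell\le\log_2\epsilon^{-1}$. This proves the worst-case query bound. We prove the other two bounds first for a single phase with a fixed starting time.

**Updates.** Fix an update, and let $\Lambda$ be the value of $f+K$ at that time. Any epoch that could end at this update has $\Phi_{\ell+1}=\Theta(\Lambda)$. It starts within the preceding $O(\Lambda)$ updates and lasts for $\Omega(\Lambda)$ updates, so only $O(1)$ such epochs occur. Each ends at this particular update with probability $O(1/\Lambda)$. By Lemma 7.1, regime changes contribute $O(1)$ expected time and $O(1)$ expected backyard insertions.

The sets of keys held in the backyard do not depend on the backyard hash functions. By Lemma 2.1, each backyard insertion takes expected time $O(1)$ and fails with probability $O(m^{-1.98})$. Together with Lemma 6.1, this gives expected update time $O(\ell+1)$.

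By Lemmas 5.3, 6.1 and 7.3, a given update aborts with probability $O(m^{-1.98})$. The initial build aborts with probability $O(m^{-0.98})$. In particular, the phase completes its schedule with probability at least $1/2$.

**Queries.** Suppose a query continues past stage $t$, where $t$ is a power of two. Queries take constant time when $\ell=0$, so assume $\ell\ge1$. No query runs for more than $O(t^*)$ stages, so $t'=\min\{t,t^*\}$ is $\Omega(t)$.

The query did not stop at stage $t'$. So its key is homed above layer $t'$, or its unit is dead, or some node of height at least $t'$ containing its home is irregular. The first event has probability at most $N_{t'}/M=2^{-\Omega(t)}$. Lemmas 7.2 and 5.3 give the same bound for the other two. Since $t$ stages take time $O(t)$, the tail bound follows.

**Combining phases.** Fix an operation, and let $m$ be the array size at that time. Only a phase starting within the preceding $m/49$ updates can contain it. A phase starting in this window is scheduled for $\Omega(m)$ updates and, given the past, completes them with probability at least $1/2$. So the expected number of phases starting in the window is $O(1)$.

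Each phase has fresh randomness. Summing the single-phase bounds over all starting times therefore loses only a constant factor.

Finally, a phase ends at this operation, by schedule or by aborting, with probability $O(1/m)$. Starting the next one takes expected time $O(m)$, including retries. This adds $O(1)$ to the expected update time. ∎

## 8 Worst-Case Updates at Load Factor 1

We now prove Theorem 1.2. Change the layout by setting $N_i=32b_i$, so that $c_i=96$. Choose $K$ so that $C\log m\le\beta<4C\log m$. Every bin, and the attic, now has $\Theta(\log m)$ slots.

The proofs of Theorem 5.1 and Lemma 5.2 apply unchanged. They use no upper bound on $\beta$, and the stated inequalities on $c_i$, $\mu_i$, $P_i$ and $F_i$ still hold. With high probability, every bin is therefore typical throughout the operation sequence. Assume that this happens.

The table has no nodes, backyard, epochs or phases. It uses $\sigma^+$ in *all* layers $1,\ldots,L$, keeps all their bins plain, and treats the attic as one bin. Every full bin outside the attic stores its counter. A query reads the two ends of the key's type and the attic.

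Before an update, compute the largest $\ell\in[1,L]$ with $f\le\beta F_\ell/4$, or take $\ell=0$ if there is none. This regime is admissible before and after the update. By Lemma 5.2(a) and induction on the layer, $\sigma^+=\sigma$ in layers $1,\ldots,\ell$. So the table's flows are those of regime $\ell$, and Lemma 5.2 shows that they are feasible. The attic has room: this follows from $n\le m$ if $\ell=L$, and from Lemma 5.2(b) otherwise.

Run the chain of Section 6, sampling single slots instead of cells, and ending at the attic if it gets there. Rewrite the counter of each visited bin that is left full. By Lemma 5.2, the chain never gets stuck.

The chain has $O(1)$ steps above layer $\ell$, each costing $O(\log m)$. In its at most $K$ rigid steps, every sample succeeds with constant probability, given the earlier samples. By a Chernoff bound, $O(\log m)$ samples suffice with high probability. The whole procedure uses $O(1)$ words of memory. ∎

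## 9 Proof of the Flow Theorem

The counts $A(q)$ and $A(e)$ are binomial with means $O(B_i)$, and conditioning on two keys changes them by at most two. Chernoff bounds handle these counts. They also handle layer $K+1$, whose expected load is at most $0.41\beta N_K$. It remains to bound $|\sigma(q)-\bar\sigma_i|$ for a fixed bin $q$ of layer $i\le K$.

**Unrolling the recurrence.** For a bin $p$, let $w(p)$ be the probability that a walk from $p$ along uniformly random edges visits $q$. In particular, $w=0$ above layer $i$. For a bin $p$ below layer $i$, define its weighted rounding error
$$Y_p=\sum_{e\text{ leaving }p}\left(\phi(e)-\frac{\sigma(p)}8\right)w(\operatorname{head}(e)).$$
Repeated substitution in (2) gives
$$\sigma(q)=\sum_pw(p)A(p)-\sum_pw(p)\operatorname{cap}(p)+\sum_pY_p.\tag{6}$$

The weights can be found exactly. Let $k=2(K-i)$, so that $b_i=2^k$. Let $J=\lceil k/3\rceil$ and $i'=\max\{0,i-J\}$. A walk from layer $i-j$ to layer $i$ prepends $3j$ random bits to its starting address and keeps the first $k$ bits. Hence:

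- if $0\le j<J$, then $w=8^{-j}$ on a dyadic interval of $32^j$ bins of layer $i-j$, and $w=0$ on the rest of that layer;
- if $j\ge J$, then $w=1/b_i$ on all of layer $i-j$.

In both cases, the average of $w$ over the layer is $1/b_i$. We treat the three sums in (6) in turn.

**The keys.** The first sum has mean $nP_i/b_i$. Because $n$ is fixed, this sum differs by a constant from $\sum_xX_x$, where
$$X_x=w(\operatorname{home}(x))-1/b_i.$$
The $X_x$ are independent and lie in $[-1,1]$. They vanish for keys homed in layers $1,\ldots,i'$. This cancellation is what lets the argument reach the smallest layers.

The expected number of keys homed in any one bin of layers $1,\ldots,i$ is at most $2B_i$. The expected number homed above layer $i'$ is at most
$$\beta N_{i'}\le\beta c_i\,b_{i'}\le B_i\,4^Jb_i\le4B_ib_i^2.$$
Therefore
$$\sum_x\mathbb EX_x^2\le2\sum_{0\le j<J}2B_i\cdot32^j\cdot64^{-j}+\frac{2\cdot4B_ib_i^2}{b_i^2}\le16B_i.$$
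By Bernstein's inequality, the first sum is within $\delta B_i/4$ of $nP_i/b_i$, except with probability $e^{-\Omega(B_i)}$. Fixing the homes of two keys moves the sum by at most two.

**The capacities.** If every cell had exactly $\beta$ slots, the second sum would be $\beta(M-N_i)/b_i$.

For $j<J$, the cells of positive weight in layer $i-j$ form $c_{i-j}\le c_i$ dyadic intervals. By (1), they contribute error at most $8^{-j}c_i$. The cells of layers $1,\ldots,i'$ all have weight $1/b_i$. Their complement $[0,N_{i'})$ consists of at most $c_i$ dyadic intervals, so they contribute error at most $c_i$. The total error is at most $3c_i$, which is below $\delta B_i/4$ for large $\beta$.

**The rounding errors.** Fix all homes and types, and reveal the offsets one bin at a time, from lower layers to higher ones. The value $\sigma(p)$ is determined before $\omega(p)$ is revealed, so the $Y_p$ are martingale differences. They satisfy $|Y_p|\le8w(p)$.

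If $p$ is in layer $i-j$ with $j>J$, then $w$ is constant on the next layer. The eight rounding errors at $p$ sum to zero, so $Y_p=0$.

For $1\le j<J$, the sum of $w(p)^2$ over layer $i-j$ is $2^{-j}$. For $j=J$, it is $4^J/b_i\le4\cdot2^{-J}$, since $k\ge3J-2$. Thus the squared bounds $(8w(p))^2$ on the nonzero differences sum to at most $256$. By Azuma's inequality, $|\sum_pY_p|\le\delta B_i/4$ except with probability $e^{-\Omega(B_i^2)}$.

Combining the three estimates in (6), except with probability $e^{-\Omega(B_i)}$ we have
$$\left|\sigma(q)-\frac{nP_i-\beta(M-N_i)}{b_i}\right|\le\frac34\delta B_i+2\le\delta B_i.$$
This proves Theorem 5.1. ∎

## 10 Conclusion

An open-addressed table does not have to choose its load factor or its size in advance. One table can have the optimal worst-case query time at every load, together with exponential query tails and logarithmic expected update time.

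We have not obtained worst-case updates and load adaptivity in the same table. It would be interesting to know whether the repairs and rebuilds behind Theorem 1.1 can be deamortized and done in place. We also do not close the $\log\log\epsilon^{-1}$ gap to the update lower bound of [KK26], and the constants in our analysis are far too large for practical use.
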